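\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Scaling limits for the Cahn-Hilliard equation]{Gaussian and non-Gaussian scaling limits for the Cahn-Hilliard equation with random initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R60, 60F05, 35K30}
\keywords{Cahn-Hilliard equation, random initial data, central limit theorem, self-similar solutions}

\begin{document}

\begin{abstract}
We determine the large scale behavior of the Cahn-Hilliard equation $\partial_tu=-\Delta^2u+\lambda\Delta(u^3)$ on $\R^d$, started from a mollified white noise, for every $d\ge1$ and every $\lambda>0$. For $d\ge3$ we prove a central limit theorem with a polynomial rate, which answers a question of Piernot and Ying [arXiv:2604.08623]. For $d=2$ the limit is a non-Gaussian self-similar solution of the same equation, and for $d=1$ it is a non-Gaussian self-similar solution of the porous medium equation. The same classification is obtained for data with power law correlations. We also show that, with one or two wells, the equation has global solutions started from white noise in every dimension, without renormalization. In the scaling critical dimension $d=2$ the mollified solutions converge in mean square, and the limit does not depend on the mollifier.
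\end{abstract}

\maketitle

\section{Introduction}

\subsection{Preliminaries and main results}

The fourth order equation
$$\partial_tu=-\Delta\big(\Delta u-F'(u)\big)$$
goes back to the work of J.~W. Cahn and J.~E. Hilliard \cite{CH,C} on the demixing of a two component alloy. The unknown $u$ is the local difference of the two concentrations and $F$ is a bulk free energy. We take $F(u)=\frac\lambda4u^4-\frac m2u^2$ with $\lambda>0$. The value $m=1$ gives two wells, and $m=0$ corresponds to the critical temperature. This is the conservative counterpart of the Allen-Cahn equation $\partial_tu=\Delta u-F'(u)$. Unlike the latter, it has no maximum principle.

A mixture that has just been cooled is disordered. Its natural initial condition is thus a stationary random field with a short correlation length, ideally a white noise. One would like to know what the solution looks like at large scales, and whether it has a limit when the correlation length is sent to zero. The deterministic theory does not cover such data. The long time analysis of J.-P. Eckmann and C.~E. Wayne \cite{EW} concerns small localized perturbations of a constant. The well-posedness theory in critical Besov spaces (see \cite{BCGKW} and its references) does not reach white noise when $d\ge2$. Indeed, the critical regularity for a cubic nonlinearity is $-1$, and white noise has regularity just below $-d/2$.

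For the Allen-Cahn equation these questions have been studied in a series of recent works. M. Hairer, K. L\^e and T. Rosati \cite{HLR} described the fronts generated by Gaussian data of subcritical amplitude; see also \cite{CM} for general subcritical heat equations. S. Gabriel, T. Rosati and N. Zygouras \cite{GRZ}, and then B. Castillo and A. Dunlap \cite{CD}, treated the critical dimension $d=2$ with a coupling that vanishes logarithmically, and found a Gaussian limit. C. Piernot and K. Ying \cite{PY} proved a central limit theorem for $\partial_tu=\Delta u-\lambda u^3$ in the supercritical dimensions $d\ge3$, for every $\lambda>0$. The proofs in \cite{CD,PY} combine the Gaussian Poincar\'e inequality with a pointwise bound on the Malliavin derivative, which comes from the maximum principle. Piernot and Ying ask in \cite[Section 1.1]{PY} for results that go beyond the maximum principle, and in particular for the analogue of their theorem for the Cahn-Hilliard equation.

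We prove this analogue here. We also find the limit in the remaining dimensions, where it is not Gaussian, and no weak coupling is needed for this.

Let $\xi$ be a white noise on $\R^d$, and write $a(D)$ for the Fourier multiplier with symbol $a(k)$. Fix
$$0<\gamma<d+2,\qquad\text{and let}\qquad\zeta=|D|^{(\gamma-d)/2}\xi .$$
The main case is $\gamma=d$, in which $\zeta=\xi$. For $\gamma<d$ the covariance of $\zeta$ is a multiple of $|x|^{-\gamma}$. Let $\varrho\in C_c^\infty(\R^d)$ be nonnegative with integral one, and put $\varrho_\eps=\eps^{-d}\varrho(\cdot/\eps)$ and $\zeta_\eps=\varrho_\eps*\zeta$. For $m\in\{0,1\}$, let $u_\eps(x,t)$ be the solution of
\begin{equation}\label{ch}
\begin{cases}
\partial_tu_\eps=Au_\eps+\lambda\Delta(u_\eps^3)\quad\text{in }\R^d\times(0,\infty),\\
u_\eps(\cdot,0)=\zeta_\eps,
\end{cases}
\qquad A=-\Delta^2-m\Delta .
\end{equation}
By this we mean the unique solution that is stationary in $x$ and has finite mean energy, as defined in Section \ref{sec:sol}. Let $v_\eps(\cdot,t)=e^{tA}\zeta_\eps$ be the solution of the linearized equation.

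We shall say that a random field $U$ solves an equation \emph{with datum $\zeta$} if it is almost surely a distributional solution on $\R^d\times(0,\infty)$ and, for every $\phi\in C_c^\infty(\R^d)$,
$$\la U(t),\phi\ra:=\int U(x,t)\phi(x)\,dx\longrightarrow\la\zeta,\phi\ra\quad\text{in mean square, as }t\downarrow0 .$$

The possible behaviors for $m=0$ can be read from two time scales.
\begin{enumerate}
\item[(1)] The linear term relaxes fluctuations of wavelength $R$ in a time $R^4$.
\item[(2)] These fluctuations have size $R^{-\gamma/2}$. The cubic term acts on them as a diffusion with coefficient $\lambda R^{-\gamma}$, and relaxes them in a time $R^{2+\gamma}/\lambda$.
\end{enumerate}
Accordingly, writing $u=u_1$ and $v=v_1$, we set
\begin{equation}\label{resc}
\alpha=\min\{4,2+\gamma\},\qquad u^{(R)}(x,t)=R^{\gamma/2}u(Rx,R^\alpha t).
\end{equation}
We also fix the exponent $\theta=(d+2-\gamma)/\big((d+2)^2+2\gamma\big)>0$.

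\begin{theorem}\label{thm:main}
Let $m=0$ and $\lambda>0$. As $R\to\infty$, the finite dimensional distributions and the covariances of $u^{(R)}$ converge to those of a field $U$ on $\R^d\times(0,\infty)$. The law of $U$ does not depend on $\varrho$ and is invariant under the scaling \eqref{resc}. Moreover:
\begin{itemize}
\item[\rm(a)] If $\gamma>2$, then $U(\cdot,t)=e^{-t\Delta^2}\zeta$. There is $C=C(d,\gamma)$ such that, whenever $\lambda t^{-(\gamma-2)/4}\le1$,
\begin{equation}\label{rate}
t^{\gamma/4}\,\E|u(x,t)-v(x,t)|^2\le C\big(\lambda t^{-(\gamma-2)/4}\big)^{\theta}.
\end{equation}
\item[\rm(b)] If $\gamma=2$, then $U$ solves $\partial_tU=-\Delta^2U+\lambda\Delta(U^3)$ with datum $\zeta$. For every $t>0$ the field $U(\cdot,t)$ is not Gaussian.
\item[\rm(c)] If $\gamma<2$, then $U$ solves $\partial_tU=\lambda\Delta(U^3)$ with datum $\zeta$. For every $t>0$ the field $U(\cdot,t)$ is not Gaussian.
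\end{itemize}
\end{theorem}

Parts (a) and (b) are deduced from the following result on the removal of the mollifier, which includes the two well potential.

\begin{theorem}\label{thm:uv}
Let $m\in\{0,1\}$ and $0<t_0<T$.
\begin{itemize}
\item[\rm(a)] There is $C=C(d,\gamma,t_0,T)$ such that, for all $\lambda\in(0,1]$,
$$\sup_{\eps>0}\ \sup_{t_0\le t\le T}\E|u_\eps(x,t)-v_\eps(x,t)|^2\le C\lambda^\theta .$$
\item[\rm(b)] For fixed $\lambda>0$, the family $(u_\eps)$ is tight in $L^3_{\rm loc}(\R^d\times(0,\infty))$. If $(\zeta,U)$ is a limit point in law of $(\zeta,u_\eps)$ as $\eps\to0$, then $U$ solves $\partial_tU=AU+\lambda\Delta(U^3)$ with datum $\zeta$, and $U$ is not Gaussian.
\item[\rm(c)] If $\gamma\le2$, then for fixed $\lambda>0$ the variables $u_\eps(x,t)$ converge in mean square as $\eps\to0$, uniformly in $x\in\R^d$ and $t\in[t_0,T]$. The limit does not depend on $\varrho$.
\end{itemize}
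\end{theorem}

\begin{remark}
For white noise, the three cases of Theorem \ref{thm:main} are $d\ge3$, $d=2$ and $d=1$. The variance of $u(x,t)$ is then asymptotic to a positive multiple of $t^{-d/4}$, $t^{-1/2}$ and $t^{-1/3}$, respectively. In the central limit theorem of \cite{PY} the limiting variance depends on $\lambda$, whereas in (a) it does not.

By Theorem \ref{thm:uv}, if $\lambda=\lambda_\eps$ tends to zero, however slowly, then $u_\eps$ converges to $e^{tA}\zeta$, while for fixed $\lambda$ no limit point is Gaussian. For $\gamma>2$ and fixed $\lambda$ we do not prove that the limit point is unique. The exponent $\theta$ is not claimed to be optimal.
\end{remark}

\subsection{Outline of the proof}

The Cahn-Hilliard equation is a gradient flow in $H^{-1}$, and in that space the cubic term is monotone. This classical fact (see \cite{Br2}, and \cite{DD} for the stochastic equation) takes the place of the maximum principle. It cannot be applied directly. For $\gamma\ge2$ the short waves of $\zeta$ have infinite $H^{-1}$ norm per unit volume, and for $\gamma\le2$ so do the long waves. We proceed in three stages.

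\begin{itemize}
\item[-] [{\bf Scaling Stage}] We construct the solution as a gradient flow on a Hilbert space of stationary fields, estimate the Gaussian term, and record the effect of \eqref{resc}.

\item[-] [{\bf Stage I}] We cut the datum at a wavelength $r$. Let $y^r$ be the \emph{nonlinear} evolution of the short waves and $z^r$ the \emph{linear} evolution of the long waves. The $H^{-1}$ contraction and the Gaussian Poincar\'e inequality show that the spectral density of $y^r$ stays below $Cr^{d+2-\gamma}|k|^2$, whatever the coupling. So $y^r$ cannot escape dissipation by moving to long wavelengths, and it decays at a rate independent of $\eps$. Monotonicity then bounds $u_\eps-y^r-z^r$ in terms of $y^r$ and $z^r$. The outcome is Lemma \ref{lem:split}.

\item[-] [{\bf Stage II}] We choose $r$. A small $r$ gives the Gaussian limit. For $\gamma=2$ we take $r$ to be a large multiple of $t^{1/4}$ and find that the distance between two mollified solutions decreases on every dyadic time interval, until it is small. A computation of the fourth cumulant shows that the limits at fixed coupling are not Gaussian.
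\end{itemize}

The three stages occupy Sections \ref{sec:scaling}, \ref{sec:I} and \ref{sec:II}. The bound on the spectral density is proved in the Appendix. Throughout, $t\le T$, and the positive constants $c,C$ depend only on $d$, $\gamma$ and $T$ unless stated otherwise.

\section{Scaling Stage}\label{sec:scaling}

\subsection{Stationary solutions}\label{sec:sol}

We work on the canonical probability space of $\xi$, with its shifts $\tau_x$, and $L^p$ denotes the Lebesgue spaces over it. As is usual in homogenization \cite{PV}, a random variable $G\in L^2$ is identified with the stationary field $G(x)=G\circ\tau_x$. In particular $u(t)$ stands for both $u(0,t)$ and $u(\cdot,t)$.

The spectral measure $S_G$ is defined by $\E[G(x)G(0)]=\int e^{ik\cdot x}S_G(dk)$, and we put
$$\|G\|_s^2=\int|k|^{2s}S_G(dk),\qquad\|G\|=\|G\|_0 .$$
Thus $\|G\|^2=\E G^2$, $\|G\|_1^2=\E|\nabla G|^2$, and
\begin{equation}\label{interp}
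\|G\|^2\le\|G\|_{-1}\|G\|_1,\qquad\E\la G,\phi\ra^2=\int|\hat\phi|^2\,dS_G,
\end{equation}
where $\hat\phi(k)=\int e^{-ik\cdot x}\phi(x)dx$. Let $\cH$ be the completion of $\{G\in L^2:\|G\|_{-1}<\infty\}$ for the norm $\|\cdot\|_{-1}$, with scalar product $(\cdot,\cdot)_{-1}$. By the spectral theorem, $\cH$ and $L^2$ are weighted Lebesgue spaces over one measure space, so their intersection is unambiguous. Let
$$V=\{G\in\cH\cap L^4:\|G\|_1<\infty\}.$$

We use two standard facts. In both, $\Phi$ and $\Phi_n$ are proper, convex and lower semicontinuous functions on $\cH$, and $\omega\in\{0,1\}$.

\smallskip
\noindent{\bf(G1)} \cite[Chapter III]{Br}. For $w_0$ in the closure of $\{\Phi<\infty\}$, the problem
$$\dot w+\partial\Phi(w)\ni\omega w,\qquad w(0)=w_0,$$
has a unique continuous solution that is locally absolutely continuous on $(0,\infty)$. If $\Phi(w_0)<\infty$, then $\dot w\in L^2(0,T;\cH)$ and $\Phi(w)-\frac\omega2\|w\|_{-1}^2$ is nonincreasing. If $\omega=0$ and $\Phi\ge0$, then for every $t>0$
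\begin{equation}\label{smooth}
\Phi(w(t))\le\Phi(0)+\frac{\|w_0\|_{-1}^2}{2t},\qquad\min_{p\in\partial\Phi(w(t))}\|p\|_{-1}^2\le\frac2t\,\Phi(w(t/2)).
\end{equation}

\noindent{\bf(G2)} Suppose that $\Phi_n\to\Phi$ in the sense of Mosco. That is, $\liminf\Phi_n(G_n)\ge\Phi(G)$ whenever $G_n\to G$ weakly, and every $G$ is the strong limit of a sequence with $\Phi_n(G_n)\to\Phi(G)$. If the initial points converge in $\cH$, then the solutions in (G1) converge in $C([0,T];\cH)$. For a fixed right hand side this is \cite[Theorem 3.66]{At} together with \cite[Th\'eor\`eme 3.16]{Br}. The case $\omega=1$ follows by taking the limit solution as right hand side and applying Gronwall's lemma. An increasing sequence with a proper supremum converges to it in the sense of Mosco.
\smallskip

Call a datum \emph{admissible} if it has the form $u_0=a(D)\xi$, where $a(-k)=\overline{a(k)}$, $a$ decays faster than any power at infinity, and
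\begin{equation}\label{adm}
|a(k)|^2\le|k|^{\gamma-d}.
\end{equation}
It is a smooth centered Gaussian field with spectral measure $(2\pi)^{-d}|a|^2dk$. Every $\zeta_\eps$ is admissible.

Define the mean energy $\cE(u)=\E\big[\frac12|\nabla u|^2-\frac m2u^2+\frac\lambda4u^4\big]$ and
\begin{equation}\label{Psi}
\Psi(w)=\cE(u_0+w)+\tfrac12\|w\|_{-1}^2\ \text{ for }w\in V,\qquad\Psi=+\infty\ \text{ on }\cH\setminus V.
\end{equation}
By \eqref{interp},
\begin{equation}\label{mass}
2m\|w\|^2\le\|w\|_1^2+\|w\|_{-1}^2 .
\end{equation}
Hence $\Psi$ is convex and its sublevel sets are bounded in the reflexive space $V$. It is therefore lower semicontinuous on $\cH$.

The \emph{solution with datum $u_0$} is $u=u_0+w$, where $\dot w+\partial\Psi(w)\ni w$ and $w(0)=0$. Since $\Psi$ is differentiable along $V$, it is the unique $u$ such that $u(0)=u_0$, $u-u_0\in H^1(0,T;\cH)\cap L^\infty(0,T;V)$ and, for almost every $t$,
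\begin{equation}\label{weak}
(\dot u,G)_{-1}+\E\big[\nabla u\cdot\nabla G-muG+\lambda u^3G\big]=0\qquad\text{for all }G\in V.
\end{equation}
By (G1), $\cE(u(t))$ is nonincreasing. Take $G=\Delta(\phi*B)$ in \eqref{weak}, with $\phi\in C_c^\infty$ and $B$ an arbitrary bounded random variable. This shows that $u$ is almost surely a distributional solution of $\partial_tu=Au+\lambda\Delta(u^3)$. The linear evolution $e^{tA}u_0$ belongs to the same class and satisfies \eqref{weak} with $\lambda=0$.

\subsection{The Gaussian term}

Fix an admissible datum $u_0$. Let $u$ be the corresponding solution and $v(t)=e^{tA}u_0$. For $r>0$ define
\begin{equation}\label{yz}
\begin{gathered}
y^r=\text{the solution with datum }\mathbf 1_{\{|D|>1/r\}}u_0,\\
z^r(t)=e^{tA}\mathbf 1_{\{|D|\le1/r\}}u_0,\qquad w^r=u-y^r-z^r .
\end{gathered}
\end{equation}
Put $\beta=d+2-\gamma>0$. By \eqref{adm},
\begin{equation}\label{high}
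|a(k)|^2\le r^\beta|k|^2\qquad\text{for }|k|>1/r .
\end{equation}
The square of the symbol of $e^{tA}$ is at most $e^{t-t|k|^4}$. Integrating \eqref{adm} and \eqref{high}, and using that $z^r$ is Gaussian, we get
\begin{equation}\label{lin}
\big(\E z^r(t)^4\big)^{1/2}=\sqrt3\,\|z^r(t)\|^2\le Cr^{-\gamma},\qquad\|v(t)-z^r(t)\|_{-1}^2\le Cr^\beta t^{-d/4}.
\end{equation}

\subsection{Changes of scale}\label{sec:resc}

Let $m=0$. The map $\xi\mapsto R^{d/2}\xi(R\,\cdot)$ preserves the law of the noise, and it turns $\zeta_{1/R}$ into $R^{\gamma/2}\zeta_1(R\,\cdot)$. By uniqueness, the field $u^{(R)}$ in \eqref{resc} has the law of the solution with datum $\zeta_{1/R}$ of
\begin{align}
\partial_tu&=-\Delta^2u+\lambda R^{2-\gamma}\Delta(u^3)&&\text{if }\gamma\ge2,\label{sc1}\\
\partial_tu&=-R^{\gamma-2}\Delta^2u+\lambda\Delta(u^3)&&\text{if }\gamma<2.\label{sc2}
\end{align}
In the first case the identity in law holds jointly with the linear evolutions. In the second case the solution is defined as above, with the factor $R^{\gamma-2}$ in front of the gradient term of $\cE$.

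\section{Stage I}\label{sec:I}

All estimates in this section are uniform over admissible data.

We first draw two consequences from the monotonicity of the cube. For the stochastic Allen-Cahn equation, Brassesco, Valle and Vares \cite[Section 3]{BVV} use monotonicity, through the order, to bound the distance to the linear solution in terms of the linear solution alone. Part (b) below is a bound of this type, with the order replaced by the scalar product of $\cH$.

\begin{lemma}\label{lem:mono}\
\begin{itemize}
\item[\rm(a)] Let $u,\tilde u$ be solutions with admissible data, and $q=u-\tilde u$. If $\|q(0)\|_{-1}<\infty$, then
$$\frac d{dt}\|q\|_{-1}^2+\|q\|_1^2+\frac\lambda2\E q^4\le\|q\|_{-1}^2 .$$
\item[\rm(b)] With the notation \eqref{yz},
$$\|w^r(t)\|_{-1}^2\le C\lambda\int_0^t\E\big[(y^r)^2(z^r)^2+(z^r)^4\big]ds .$$
\end{itemize}
\end{lemma}

\begin{proof}
For (a), subtract the two equations \eqref{weak} and take $G=q$. Then use \eqref{mass} and the inequality $(u^3-\tilde u^3)q\ge q^4/4$.

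For (b) we drop the index $r$. Subtract the equations of $y$ and $z$ from that of $u$, and take $G=w$. By \eqref{mass},
$$\frac d{dt}\|w\|_{-1}^2\le\|w\|_{-1}^2-2\lambda\,\E\big[(u^3-y^3)w\big].$$
Let $p=u-y$, so that $w=p-z$. Then
$$-(u^3-y^3)w=(3y^2+3yp+p^2)\,p\,(z-p).$$
The first factor is nonnegative, so the product can be positive only when $p$ lies between $0$ and $z$. In that case $p(z-p)\le z^2/4$, and the first factor is at most $5y^2+3z^2$. Thus $-(u^3-y^3)w\le2(y^2z^2+z^4)$ in all cases. Since $w(0)=0$, Gronwall's lemma gives (b).
\end{proof}

The next lemma says that the bound \eqref{high} survives the nonlinear evolution.

\begin{lemma}\label{lem:spec}
For all $\lambda,r>0$ and $t\ge0$,
$$S_{y^r(t)}(dk)\le(2\pi)^{-d}e^{t}\,r^\beta|k|^2\,dk .$$
\end{lemma}

Its proof is in the Appendix. We turn it into decay estimates by the Fourier splitting method of M.~E. Schonbek \cite{S}.

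\begin{lemma}\label{lem:split}
For all $\lambda,r>0$ and $0<t\le T$, with $g=\lambda t\,r^{-\gamma-2}$,
\begin{align}
\|y^r(t)\|_{-1}^2&\le Cr^\beta t^{-d/4},\label{y}\\
\|w^r(t)\|_{-1}^2&\le Cr^{2-\gamma}\big(g^{2/(d+4)}+g\big).\label{w}
\end{align}
\end{lemma}

\begin{proof}
Write $y=y^r$ and $B=r^\beta$, and let
$$X(t)=e^{-t}\|y(t)\|_{-1}^2,\qquad Q(t)=\big(\E y(t)^4\big)^{1/2}\ge\|y(t)\|^2 .$$
Lemma \ref{lem:mono}(a), applied to $y$ and to the zero solution, gives
\begin{equation}\label{X}
\dot X\le-c\big(\|y\|_1^2+\lambda Q^2\big).
\end{equation}
Split the integral defining $\|y\|_{-1}^2$ at $|k|=\kappa$. By Lemma \ref{lem:spec},
$$X\le C_1B\kappa^d+\min\big\{\kappa^{-4}\|y\|_1^2,\ \kappa^{-2}Q\big\}\qquad\text{for every }\kappa>0 .$$
As long as $X>0$ we may choose $\kappa^d=X/(2C_1B)$, and we obtain
$$\|y\|_1^2\ge cX(X/B)^{4/d},\qquad Q\ge cX(X/B)^{2/d}.$$
Inserting each of these into \eqref{X},
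$$\dot X\le-cB^{-4/d}X^{1+4/d},\qquad\dot X\le-c\lambda B^{-4/d}X^{2+4/d}.$$
Whatever the value of $X(0)$, it follows that
\begin{equation}\label{X2}
X(t)\le CBt^{-d/4},\qquad X(t)\le CB^{4/(d+4)}(\lambda t)^{-d/(d+4)}.
\end{equation}
The first bound is \eqref{y}.

For $2s\le T$, the Cauchy-Schwarz inequality, \eqref{X} and the second bound in \eqref{X2} give
$$\lambda\int_s^{2s}Q\le(\lambda s)^{1/2}\Big(\lambda\int_s^{2s}Q^2\Big)^{1/2}\le C\big(\lambda sX(s)\big)^{1/2}\le C(B\lambda s)^{2/(d+4)}.$$
Sum over $s=2^{-j}t$, $j\ge1$. Since $B\lambda t=r^{d+4}g$, we find
$$\lambda\int_0^tQ\le Cr^2g^{2/(d+4)}.$$
Finally, by Lemma \ref{lem:mono}(b), the Cauchy-Schwarz inequality and \eqref{lin},
$$\|w^r(t)\|_{-1}^2\le Cr^{-\gamma}\lambda\int_0^tQ+C\lambda t\,r^{-2\gamma},$$
and this is \eqref{w}.
\end{proof}

We close this stage with bounds at positive times and near time zero.

\begin{lemma}\label{lem:apriori}
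Let $\lambda\le\Lambda$ and $0<t_0<T$.
\begin{itemize}
\item[\rm(a)] For $t_0\le t\le T$,
$$\|u(t)\|^2+\|u(t)\|_1^2+\lambda\E u(t)^4\le C(d,\gamma,t_0,T,\Lambda).$$
\item[\rm(b)] For every $\phi\in C_c^\infty$, $\E\la u(t)-u_0,\phi\ra^2\to0$ as $t\downarrow0$, uniformly over admissible data.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Here the constants may also depend on $t_0$ and $\Lambda$. Take $r=1$, and write $z=z^1$ and $h=u-z=y^1+w^1$. By Lemma \ref{lem:split}, $\|h\|_{-1}\le C$ on $[t_0/2,T]$. By \eqref{lin}, $\|z\|_1\le\|z\|\le C$ and $\E z^4\le C$.

Subtract the equation of $z$ from \eqref{weak} and take $G=h$. Using \eqref{mass} and $u^3h\ge\frac14(u^4-z^4)$, we get
$$\frac d{dt}\|h\|_{-1}^2+\|h\|_1^2+\frac\lambda2\E u^4\le\|h\|_{-1}^2+\frac\lambda2\E z^4 .$$
Integration over $[t_0/2,t_0]$ shows that $\cE(u(s))\le C$ for some $s\le t_0$. Hence $\cE(u(t))\le C$ for $t_0\le t\le T$. For these times we also have
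$$\|u\|^2\le2\|z\|^2+2\|h\|_{-1}\|h\|_1\le C+C\|u\|_1 .$$
Together with the bound on $\cE(u)$, this proves (a).

(b) Write
$$u(t)-u_0=y^r(t)-y^r(0)+\big(z^r(t)-z^r(0)\big)+w^r(t)$$
and test against $\phi$. By Lemma \ref{lem:spec} and \eqref{interp}, each of the first two terms has second moment at most $Cr^\beta\int|\nabla\phi|^2$. The third has second moment at most $C_{r,\phi}t^2$. The last has second moment at most $C_\phi\|w^r(t)\|_{-1}^2$, which tends to zero with $t$ by \eqref{w}. Let $t\to0$ and then $r\to0$.
\end{proof}

\section{Stage II}\label{sec:II}

We begin with the Gaussian limit.

\begin{proof}[Proof of {\rm(a)} in Theorem \ref{thm:uv}]
The constants may depend on $t_0$. Define $r\in(0,1]$ by $\lambda=r^{\gamma+2+d(d+4)/2}$. For $t\le T$ we have $g\le Tr^{d(d+4)/2}$, so \eqref{w} gives $\|w^r(t)\|_{-1}^2\le Cr^{2-\gamma+d}=Cr^\beta$. Since
$$u_\eps-v_\eps=y^r+w^r-(v_\eps-z^r),$$
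it follows from \eqref{y} and \eqref{lin} that $\|u_\eps-v_\eps\|_{-1}^2\le Cr^\beta$ on $[t_0,T]$. On this interval $\|u_\eps\|_1\le C$ by Lemma \ref{lem:apriori}, and $\|v_\eps\|_1\le C$ by \eqref{adm}. By \eqref{interp}, $\|u_\eps-v_\eps\|^2\le Cr^{\beta/2}=C\lambda^\theta$.
\end{proof}

The next lemma shows that a solution of the nonlinear equation cannot remain Gaussian.

\begin{lemma}\label{lem:ng}
Let $L=A$ or $L=0$, and let $\lambda>0$. Let $U$ be a centered random field, stationary in $x$, with $\E U(x,t)^4$ locally bounded in $t>0$. Suppose that $U$ solves $\partial_tU=LU+\lambda\Delta(U^3)$ with datum $\zeta$. Then $U(\cdot,t)$ cannot be Gaussian for almost every $t>0$.
\end{lemma}

\begin{proof}
Suppose that it is. Choose an even $\phi\in C_c^\infty$ with $\hat\phi>0$ everywhere, for instance $\phi=e^{-|x|^2}(\psi*\psi)$ with $\psi\in C_c^\infty$ real, even and nonzero. The process $X(t)=\la U(t),\phi\ra$ is locally absolutely continuous, and
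$$\dot X=\la U,L\phi\ra+\lambda\la U^3,\Delta\phi\ra .$$
Locally in time, $\dot X$ is bounded in $L^{4/3}$, and the Gaussian variable $X$ has bounded moments of all orders. We may therefore differentiate the identity $\E X^4=3\sigma^4$, where $\sigma^2=\E X^2$. This gives, for almost every $t$,
\begin{equation}\label{cum}
\E\big[(X^3-3\sigma^2X)\dot X\big]=0 .
\end{equation}
If $(X,Z)$ is a centered Gaussian pair, Wick's formula gives
$$\E[(X^3-3\sigma^2X)Z]=0,\qquad\E[(X^3-3\sigma^2X)Z^3]=6(\E XZ)^3 .$$
We apply this with $Z=U(x,t)$. Let $S$ be the spectral measure of $U(\cdot,t)$ and let $\mu=\hat\phi\,S$, a finite nonnegative measure. Then $\E[XU(x,t)]=\int e^{ik\cdot x}\mu(dk)$, and \eqref{cum} becomes
$$0=\int\Delta\phi(x)\Big(\int e^{ik\cdot x}\mu(dk)\Big)^3dx=-\int|k|^2\hat\phi(k)\,(\mu*\mu*\mu)(dk).$$
So $\mu*\mu*\mu$ is carried by $\{0\}$. If $k$ is in the support of $\mu$, then $3k$ is in the support of $\mu*\mu*\mu$. Hence $S$ is also carried by $\{0\}$.

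Consequently $\la U(t),\chi\ra=0$ for almost every $t$, for any nonzero $\chi\in C_c^\infty$ with integral zero. This is impossible, because $\la U(t),\chi\ra\to\la\zeta,\chi\ra$ as $t\downarrow0$, and the limit has positive variance.
\end{proof}

\begin{proof}[Proof of {\rm(b)} in Theorem \ref{thm:uv}]
Let $K\subset\R^d$ be a ball and $I=[t_0,T]$. By Lemma \ref{lem:apriori}(a) and stationarity, $u_\eps$ is bounded in probability in $L^2(I;H^1(K))\cap L^4(K\times I)$. By the equation, $\partial_tu_\eps$ is bounded in probability in $L^{4/3}(I;W^{-4,4/3}(K))$. The Aubin-Lions lemma gives tightness in $L^2(K\times I)$, and interpolation with $L^4$ gives it in $L^3(K\times I)$.

Let $(\zeta,U)$ be a limit point. The set of distributional solutions is closed in $L^3_{\rm loc}$, so $U$ solves the equation. It is centered and stationary in $x$, and by Fatou's lemma $\E U^4$ is locally bounded in $t>0$.

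Fix $\phi\in C_c^\infty$ and $\eta>0$. We have $\la\zeta_\eps,\phi\ra\to\la\zeta,\phi\ra$ in $L^2$. By Lemma \ref{lem:apriori}(b) and Fatou's lemma, there is thus $s>0$ such that
$$\E\int_J\la U(t)-\zeta,\phi\ra^2dt\le\eta\,|J|\qquad\text{for every compact interval }J\subset(0,s).$$
By the equation, $t\mapsto\la U(t),\phi\ra$ has a continuous version. Shrinking $J$ to a point, we get $\E\la U(t)-\zeta,\phi\ra^2\le\eta$ for all $t\in(0,s)$. So $U$ has datum $\zeta$, and it is not Gaussian by Lemma \ref{lem:ng}.
\end{proof}

\begin{proof}[Proof of {\rm(c)} in Theorem \ref{thm:uv}]
The constants may depend on $\lambda$. Let $u$ and $\tilde u$ be the solutions with data $\varrho_\eps*\zeta$ and $\tilde\varrho_{\tilde\eps}*\zeta$, where $\tilde\varrho$ is a second mollifier, and let $q=u-\tilde u$. The Fourier transforms of $\varrho_\eps$ and $\tilde\varrho_{\tilde\eps}$ differ by at most $\min\{2,\delta|k|\}$, where
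$$\delta=\eps\int|x|\varrho+\tilde\eps\int|x|\tilde\varrho .$$
In particular $\|q(0)\|_{-1}<\infty$. Put $Y(t)=e^{-t}\|q(t)\|_{-1}^2$. By Lemma \ref{lem:mono}(a),
\begin{equation}\label{Y}
\dot Y\le-e^{-t}\|q\|_1^2 .
\end{equation}
In view of \eqref{interp} and Lemma \ref{lem:apriori}(a), it suffices to prove that $Y(t_0)\to0$ as $\delta\to0$.

If $\gamma<2$ this is immediate, since
$$Y(t_0)\le Y(0)\le C\int\min\{1,\delta|k|\}^2\,|k|^{\gamma-d-2}dk=C\delta^{2-\gamma}.$$

Let now $\gamma=2$, so that $\beta=d$ and $g=\lambda tr^{-4}$, and assume $\delta^4\le t_0$. In this case $Y(0)$ is not bounded uniformly in $\eps$ and $\tilde\eps$. For any $r>0$, write
\begin{equation}\label{q}
q=(y^r-\tilde y^r)+(z^r-\tilde z^r)+(w^r-\tilde w^r).
\end{equation}
The middle term satisfies
$$\|z^r-\tilde z^r\|_{-1}^2\le C\delta^2\int_{|k|\le1/r}|k|^{2-d}dk=C\delta^2r^{-2}.$$
We first take $t=\delta^4$ and $r=\delta$. Then $g=\lambda$, and Lemma \ref{lem:split} gives
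\begin{equation}\label{Y0}
Y(\delta^4)\le C .
\end{equation}

Next let $\delta^4\le t\le T$ and $\kappa>0$. On $\{|k|\le\kappa\}$ we use \eqref{q}, with Lemma \ref{lem:spec} for the first term and \eqref{w} for the last. On $\{|k|>\kappa\}$ we use the norm $\|q\|_1$. This yields
$$\|q(t)\|_{-1}^2\le C\Big((r\kappa)^d+\delta^2r^{-2}+g^{2/(d+4)}+g\Big)+\kappa^{-4}\|q(t)\|_1^2 .$$
Given $\eta\in(0,1]$, choose
$$r^4=t\,\eta^{-(d+4)/2},\qquad\kappa=\eta^{1/d}/r .$$
Then $(r\kappa)^d=\eta$, $\delta^2r^{-2}\le\eta^{(d+4)/4}\le\eta$ and $g=\lambda\eta^{(d+4)/2}$. With $N=\frac{d+4}2+\frac4d$, we obtain
$$\|q(t)\|_{-1}^2\le C_2\eta+t\,\eta^{-N}\|q(t)\|_1^2,$$
where $C_2$ does not depend on $\eta$, $\delta$ or $t$. Combined with \eqref{Y}, this gives
$$\dot Y\le-\frac{\eta^N}t\,(Y-C_2\eta)\qquad\text{on }[\delta^4,T].$$
So $t^{\eta^N}(Y-C_2\eta)$ is nonincreasing there, and by \eqref{Y0}
$$Y(t_0)\le C_2\eta+C\big(\delta^4/t_0\big)^{\eta^N}.$$
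Let $\delta\to0$ and then $\eta\to0$.
\end{proof}

It remains to pass to the limit in \eqref{sc2}.

\begin{lemma}\label{lem:pme}
Let $\gamma<2$, and let $\bar u_R$ be the solution of \eqref{sc2} with datum $\zeta_{1/R}$. For every $t>0$, $\bar u_R(t)$ converges in $L^4$ as $R\to\infty$. The limit $U$ does not depend on $\varrho$, its fourth moment is locally bounded in $t>0$, and it solves $\partial_tU=\lambda\Delta(U^3)$ with datum $\zeta$.
\end{lemma}

\begin{proof}
Let $\nu=R^{\gamma-2}$, which tends to zero. Put $\zeta^\flat=\mathbf 1_{\{|D|\le1\}}\zeta$ and $w_R=\bar u_R-\zeta^\flat$. Then $w_R(0)\in V$, and $w_R$ is the gradient flow in $\cH$ of
$$\Phi_R(w)=\E\Big[\frac\nu2|\nabla(\zeta^\flat+w)|^2+\frac\lambda4(\zeta^\flat+w)^4\Big],\qquad w\in V.$$
Since $\int_{|k|>1}|k|^{\gamma-d-2}dk<\infty$, the field $\zeta-\zeta^\flat$ belongs to $\cH$, and $w_R(0)\to\zeta-\zeta^\flat$ in $\cH$.

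Let $\Phi(w)=\frac\lambda4\E(\zeta^\flat+w)^4$ on $\cH\cap L^4$, and $\Phi=+\infty$ elsewhere. It is convex and weakly lower semicontinuous, and $\Phi_R\ge\Phi$. For $G\in\cH\cap L^4$, the variables $G_R=e^{\sqrt\nu\Delta}G$ converge to $G$ in $\cH$ and in $L^4$, and $\nu\|G_R\|_1^2\le\sqrt\nu\,\|G\|^2$. Thus $\Phi_R(G_R)\to\Phi(G)$, and $\Phi_R\to\Phi$ in the sense of Mosco. By (G2), $w_R$ converges in $C([0,T];\cH)$ to the gradient flow $w$ of $\Phi$ started at $\zeta-\zeta^\flat$. Set $U=\zeta^\flat+w$.

By \eqref{smooth}, $\bar u_R(t)$ is bounded in $L^4$, locally uniformly in $t>0$. Hence it converges to $U(t)$ weakly in $L^4$. Again by \eqref{smooth}, $\partial\Phi_R(w_R(t))$ contains an element whose norm is at most a constant $C_t$ independent of $R$. Taking $G=w(t)$ above, we get
$$\frac\lambda4\E\bar u_R(t)^4\le\Phi_R(w_R(t))\le\Phi_R(G_R)+C_t\|G_R-w_R(t)\|_{-1}\longrightarrow\frac\lambda4\E U(t)^4 .$$
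Since $L^4$ is uniformly convex, the convergence is strong. By dominated convergence we may pass to the limit in the distributional form of \eqref{sc2}. The datum is attained because $w$ is continuous in $\cH$ at $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use the identities in law of Section \ref{sec:resc}.

If $\gamma>2$, the coupling in \eqref{sc1} tends to zero. By Theorem \ref{thm:uv}(a), and since $e^{-t\Delta^2}\zeta_{1/R}\to e^{-t\Delta^2}\zeta$ in $L^2$, the solution of \eqref{sc1} converges to $e^{-t\Delta^2}\zeta$ in $L^2$ at every $(x,t)$. The bound \eqref{rate} is Theorem \ref{thm:uv}(a) at time one, with $R=t^{1/4}$.

If $\gamma=2$, the coupling in \eqref{sc1} equals $\lambda$. By Theorem \ref{thm:uv}(b) and (c), the solution converges in $L^2$ at every $(x,t)$ to a solution with datum $\zeta$. If $\gamma<2$, the corresponding statement for \eqref{sc2} is Lemma \ref{lem:pme}.

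In all three cases the finite dimensional distributions and the covariances converge, and the limit does not depend on $\varrho$. Its law is scale invariant because $(u^{(R)})^{(R')}=u^{(RR')}$.

Finally, let $\gamma\le2$. If $U(\cdot,t)$ were Gaussian for one $t>0$, it would be Gaussian for all $t>0$ by scale invariance. This is excluded by Lemma \ref{lem:ng}.
\end{proof}

\appendix
\section{The variance estimate}

\begin{proof}[Proof of Lemma \ref{lem:spec}]
Write $y=y^r$ and $y_0=a^r(D)\xi$, where $a^r=a\,\mathbf 1_{\{|k|>1/r\}}$. We shall prove that, for every real Schwartz function $\phi$,
\begin{equation}\label{var}
\E\la y(t),\phi\ra^2\le e^tr^\beta\int|\nabla\phi|^2dx .
\end{equation}
This implies the lemma by \eqref{interp}, because $S_{y(t)}$ is even and $\hat\phi$ can be any real even function in $C_c^\infty$.

\smallskip
\emph{Truncation.} Let $W_n$ be the even function with $W_n(0)=0$ and $W_n''(s)=\min\{3s^2,n\}$. It increases to $s^4/4$ as $n\to\infty$. Define $\Psi_n$ on $\{w\in\cH:\|w\|_1<\infty\}$ as in \eqref{Psi}, for the datum $y_0$ and with $W_n$ in place of $s^4/4$. These functions are convex and lower semicontinuous, and they increase to $\Psi$.

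Let $y_n$ be the corresponding solutions. By (G2), $\|y_n(t)-y(t)\|_{-1}\to0$, so $\la y_n(t),\phi\ra\to\la y(t),\phi\ra$ in $L^2$. It is therefore enough to prove \eqref{var} for $y_n$. Note that $y_n(t)$ is centered, since it belongs to $\cH\cap L^2$.

\smallskip
\emph{A pathwise solution map.} Let $\mathcal X$ be the separable Banach space of continuous functions $f$ on $\R^d$ with $f(x)=o(|x|)$ at infinity, normed by $\sup|f(x)|/(1+|x|)$. The smooth stationary Gaussian field $y_0$ belongs to $\mathcal X$ almost surely. For $t\le T$, the kernel $P_t$ of $e^{tA}$ satisfies
$$\int(1+|x|)|P_t|\,dx\le C,\qquad\int(1+|x|)|\Delta P_t|\,dx\le Ct^{-1/2}.$$
Since $W_n'$ is Lipschitz, Picard iteration solves the equation
\begin{equation}\label{mild}
Z(t)=e^{tA}f+\lambda\int_0^t\Delta e^{(t-s)A}W_n'(Z(s))\,ds
\end{equation}
uniquely in $C([0,T];\mathcal X)$. Its solution $Z(t)=\mathcal S_tf$ is continuous in $f\in\mathcal X$.

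For $f=y_0$, the same iterates converge in $C([0,T];L^2)$ to the unique stationary solution of \eqref{mild} in that space. By Duhamel's formula this solution is $y_n$. Hence $y_n(\cdot,t)=\mathcal S_ty_0$ almost surely.

\smallskip
\emph{Cameron-Martin shifts.} Let $f\in\mathcal X$, and let $h=a^r(D)\psi$ with $\psi\in L^2(\R^d)$. Put $q(t)=\mathcal S_t(f+h)-\mathcal S_tf$. The differences of the Picard iterates are bounded in $L^2(\R^d)$, uniformly on $[0,T]$, and hence so is $q$. It satisfies
$$\partial_t\hat q=(m|k|^2-|k|^4)\,\hat q-\lambda|k|^2\,\widehat{bq},\qquad q(0)=h,$$
where $b(x,t)\in[0,n]$ is a difference quotient of $W_n'$.

Let $\Gamma_M=\{1/M\le|k|\le M\}$. Since $2(m|k|^2-|k|^4)\le1$,
$$e^{-t}\int_{\Gamma_M}\frac{|\hat q(t)|^2}{|k|^2}dk\le\int\frac{|\hat h|^2}{|k|^2}dk-2\lambda\int_0^te^{-s}\,\mathrm{Re}\int_{\Gamma_M}\overline{\hat q}\ \widehat{bq}\,dk\,ds .$$
As $M\to\infty$, the inner integral in the last term converges boundedly to $(2\pi)^d\int bq^2dx\ge0$. By \eqref{high} we conclude that
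$$\int\frac{|\hat q(t)|^2}{|k|^2}dk\le e^t\int\frac{|\hat h|^2}{|k|^2}dk\le e^tr^\beta\int|\hat\psi|^2dk .$$
Therefore
$$\big|\la\mathcal S_t(f+h),\phi\ra-\la\mathcal S_tf,\phi\ra\big|^2\le e^tr^\beta\int|\nabla\phi|^2dx\int\psi^2dx .$$

The law of $y_0$ is a centered Gaussian measure on $\mathcal X$. The unit ball of its Cameron-Martin space is $\{a^r(D)\psi:\int\psi^2\le1\}$. We have shown that $f\mapsto\la\mathcal S_tf,\phi\ra$ is Lipschitz along this space, with squared constant $e^tr^\beta\int|\nabla\phi|^2$. By the Gaussian Poincar\'e inequality \cite[Chapter 5]{Bo}, the variance of such a function is at most its squared Lipschitz constant. This is \eqref{var} for $y_n$.
\end{proof}

\end{document}
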